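\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\tr}{\tilde\partial_r}
\newcommand{\ang}{\slashed\nabla}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\bc}{\mathbf c}

\begin{document}
\title{Local Energy Decay for Large Cubic Waves on Non-Stationary Damped Spacetimes}
\author{Claude}
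\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that integrated local energy decay (ILED) for a slowly varying, asymptotically flat, damped wave operator implies ILED for large solutions of the defocusing cubic equation. This applies to all non-trapping metrics and obstacles, and to trapping metrics under the geometric control condition. For short range metrics and compactly supported data it also gives scattering. The main step is a Liouville theorem for non-radiating solutions, which replaces the Morawetz multiplier.
\end{abstract}
\maketitle

\section{Introduction}

A basic model for a self-interacting wave in an inhomogeneous medium with friction is
\begin{equation}\label{model}
\pa_t^2u-\Delta_gu+a(x)\pa_tu+u^3=0,\qquad a\ge0,
\end{equation}
posed on an asymptotically Euclidean $\R^3$ or outside an obstacle. The energy
\[
\int \frac12|\pa_tu|^2+\frac12|\nabla_gu|^2+\frac14u^4\,dV_g
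\]
does not increase, so solutions are global \cite{Jor}. One would like to know whether the energy eventually leaves every bounded set.

Without the cubic term this is well understood. Integrated local energy decay (ILED) holds when no ray is trapped \cite{MRS,Bur,MST}. It also holds when the trapped rays meet the damping, which is the geometric control condition (GCC) \cite{BR,Kof,KMc}. Arsenault and Tohaneanu \cite{AT} treat damped operators whose metric varies slowly in time.

Much less is known for large solutions of the nonlinear equation. In Minkowski space, decay follows from the multiplier identities of Morawetz \cite{Mor} and Strauss \cite{Str}; see \cite{Yang} for recent results. Such multipliers exist only in special geometries, for instance outside star-shaped obstacles \cite{BSS} or for small perturbations of the metric \cite{LT,DL}. The microlocal multipliers of the linear theory give the nonlinear term no sign. It is natural to conjecture that non-trapping alone suffices. Lafontaine and Laurent \cite{LL} state this conjecture for the quintic equation. Under a non-reconcentration hypothesis they reduce it to a rigidity property, which they verify for certain pairs of convex obstacles.

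One may regard $u^2$ in \eqref{model} as a potential. It is then neither small nor slowly varying, and prescribed potentials of this kind can cause exponential growth, even when they are non-negative \cite{CPR}. The problem is thus an instance of the question, raised in \cite{AT}, of ILED without smallness.

Our main result, Theorem~\ref{main}, proves the conjecture for the cubic equation, and it allows damping and time-dependent metrics. Its first part says that the linear ILED estimate implies the nonlinear one at every energy level, with no further geometric hypothesis. The permitted rate of time variation depends on the energy, so for stationary coefficients there is no restriction on the data. The second part deduces scattering.

The proof shows that a solution which does not decay produces, in the limit, a nonzero solution on all of $\R$ which does not radiate. We then show that no such solution exists. The difficulty at infinity is that the cubic term is critical there: the potential $u^2$ is only logarithmically smaller than $|x|^{-2}$.

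Several ideas come from earlier work. The compactness and rigidity scheme goes back to \cite{KM}. That geometric control forces analyticity in time, and hence unique continuation, is the idea of Joly and Laurent \cite{JL}, building on \cite{HR,DLZ}; see also \cite{LLo}. Our theorem at infinity is a nonlinear relative of Kato's theorem \cite{Kat}, and of the stationarity near infinity of time-periodic spacetimes \cite{AS}. Bending a Carleman weight at nonzero time frequency is taken from \cite{MST}. Multipliers with a time-dependent scale are familiar from propagation estimates \cite{SS}.

\section{Preliminaries and Setup}

\subsection{The Damped Cubic Equation}

Let $\mathcal O\subset\{|x|<1\}$ be a compact set with smooth boundary, possibly empty, such that $\Omega=\R^3\setminus\mathcal O$ is connected. We study real solutions of
\begin{equation}\label{nlw}
Pu+\kappa u^3=0\ \text{ in }\R_+\times\Omega,\qquad u|_{\pa\Omega}=0,
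\end{equation}
where
\[
P=\Box_g+a\pa_t,\qquad \Box_g=-\pa_\alpha g^{\alpha\beta}\pa_\beta .
\]
The coefficients $g,a,\kappa$ are smooth functions of $(t,x)$. Equation \eqref{model} takes this form after multiplication by the volume density. The Dirichlet condition is always understood.

\subsection{Local Energy Norms}

We write $r=|x|$, $\pa=(\pa_t,\nabla)$ and $\tr=\pa_r+r^{-1}$, and $\ang$ is the angular part of $\nabla$. Let $B_R=\Omega\cap\{r<R\}$. For dyadic $R\ge1$ let
\[
A_R=\{x\in\Omega:R\le\jx\le2R\},\qquad \tilde A_R=A_{R/2}\cup A_R\cup A_{2R}.
\]
Sums and suprema over $R$ are dyadic. We use the densities
\begin{align*}
e_0[u]&=|\pa u|^2+\jx^{-2}u^2, & e[u]&=e_0[u]+u^4,\\
e_0'[u]&=u_t^2+(\tr u)^2+|\ang u|^2, & e'[u]&=e_0'[u]+u^4,
\end{align*}
and we set $E[u](t)=\int_\Omega e[u]\,dx$. By Sobolev embedding, $\|u\|_{L^6(A_R)}^2\lesssim\int_{A_R}e_0[u]$.

\begin{definition}
For a time interval $I$,
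\[
\|u\|_{LE^1(I)}^2=\sup_R\frac1R\int_I\int_{A_R}e_0[u],\qquad
\|F\|_{LE^*(I)}=\sum_RR^{1/2}\|F\|_{L^2(I\times A_R)}.
\]
\end{definition}

\subsection{Asymptotically Flat Metrics}

Let $m=\operatorname{diag}(-1,1,1,1)$. We assume throughout that, for some $c_0,\sigma>0$,
\begin{gather}
-g^{00}\ge c_0,\qquad g^{ij}\xi_i\xi_j\ge c_0|\xi|^2,\qquad\kappa\ge c_0,\label{ell}\\
|\pa^\mu(g-m,\,a,\,\kappa-1)|\le C_\mu\jx^{-\sigma-|\mu|}\quad\text{for all }\mu.\label{AF}
\end{gather}
Thus $\pa_t$ is uniformly timelike and the time slices are uniformly spacelike. We also assume that $a\ge0$ is supported in $\{r\le1\}$, and that $g=m$ within distance $c_0$ of $\mathcal O$. The radius $1$ is a normalization, achieved by scaling. Implicit constants may depend on $\mathcal O,c_0,\sigma$ and the $C_\mu$.

\begin{assumption}[Slow variation]\label{sv}
We have $|\pa_t(g,a,\kappa)|\le\epsilon\jx^{-1-\sigma}$.
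\end{assumption}

When $\epsilon=0$ we call the coefficients stationary, and regard them as defined for all $t\in\R$.

\subsection{Cutoff Functions and Local Estimates}

Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $\chi_{<R}=\chi(r/R)$ and $\chi_{>R}=1-\chi_{<R}$. We also fix a smooth non-decreasing $\chi_0(r)$ with $\chi_0=0$ for $r\le2$ and $\chi_0=1$ for $r\ge3$.

Since $\|u^3\|_{L^2}\lesssim\|\nabla u\|_{L^2}^3$, finite energy data give a unique global solution of \eqref{nlw}, which depends continuously on the data. The functional
\[
\cH(t)=\int\frac12\bigl(-g^{00}u_t^2+g^{ij}u_iu_j\bigr)+\frac\kappa4u^4\,dx
\]
is comparable to $E[u](t)$ by Hardy's inequality, and
\begin{equation}\label{energy}
\cH'(t)\le C\epsilon\int\jx^{-1-\sigma}e[u]\,dx .
\end{equation}
Energy estimates in domains of dependence give a constant $c\in(0,1)$ such that, for large $R$,
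\begin{equation}\label{local}
\int_{A_R}e(t)\lesssim\int_{\tilde A_R}e(s)\ \text{ if }|t-s|\le cR,\qquad
\int_{B_{2R}}e(t)\lesssim\int_{B_{3R}}e(s)\ \text{ if }|t-s|\le1 .
\end{equation}

On a unit interval $I\ni t_0$ we have the Strichartz estimate
\[
\|v\|_{L^4L^{12}}\lesssim\|\pa v(t_0)\|_{L^2}+\|Pv\|_{L^1L^2}.
\]
This is \cite{Kap} away from $\mathcal O$ and \cite{BSS} near $\mathcal O$, and the two combine by finite speed of propagation. Hence if $u$ is a solution with $E[u]\le\cE$ on $I$, or a difference of two such solutions, then
\begin{equation}\label{stri}
\|u\|_{L^4L^{12}(I\times\Omega)}\le C(\cE),\qquad
\|u\|_{L^4L^6(I\times B_R)}\le C(\cE)\|u\|_{L^\infty L^2(I\times B_R)}^{1/5}.
\end{equation}
The second bound follows from the first by H\"older's inequality.

Finally, consider a sequence of solutions with bounded energy whose coefficients converge in $C^\infty_{loc}$. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges in $L^\infty_{loc}L^2_{loc}$, and weakly in the energy space at each time. The limit solves the limiting equation.

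\subsection{The Linear Estimate}

Our only geometric hypothesis is the following.

\begin{assumption}[Linear ILED]\label{lin}
There is a constant $K$ such that, for all $0\le t_1\le t_2$ and all $v$ of finite energy,
\[
\|v\|_{LE^1[t_1,t_2]}\le K\bigl(\|\pa v(t_1)\|_{L^2}+\|Pv\|_{LE^*[t_1,t_2]}\bigr).
\]
\end{assumption}

It is known in the following cases. In (a) and (c), $K$ does not depend on $\epsilon$ once $\epsilon$ is small.
\begin{enumerate}[label=(\alph*)]
\item $\Omega=\R^3$, $a=0$, and $g$ is slowly varying and uniformly non-trapping \cite{MST}. The zero resolvent bound of \cite{MST} follows from \eqref{ell}, and their two point estimate combines with the energy inequality.
\item $\Omega=\R^3$, the coefficients are stationary, and every null geodesic that stays in a bounded set meets $\{a>0\}$ \cite{Kof}.
\item $\Omega=\R^3$, $a=a(x)$, and $g$ is slowly varying and satisfies the uniform GCC of the preprint \cite{AT}.
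\item $g=m$, $a=0$, and $\mathcal O$ is non-trapping \cite{Bur}. That paper gives the local estimate for compactly supported data and sources. One reduces to this case by subtracting $\chi_0$ times a solution in Minkowski space, and the Minkowski estimate then controls the exterior.
\end{enumerate}

Let $\tilde g=m+\chi_{>\tilde R}(g-m)$, with $\tilde R$ large. By \cite{MT}, on any interval containing $t_0$,
\begin{equation}\label{MT}
\|\pa v\|_{L^\infty L^2(\R^3)}\lesssim\|\pa v(t_0)\|_{L^2}+\|\Box_{\tilde g}v\|_{LE^*+L^1L^2}.
\end{equation}
If $g=m$ for large $r$, we may take $\tilde g=m$.

\subsection{The Main Result}

\begin{theorem}\label{main}
Given $K$ and $E_1$, there are $\epsilon>0$ and $C$ with the following property. Suppose that Assumptions~\ref{sv} and~\ref{lin} hold, and let $u$ solve \eqref{nlw} with $E[u](0)\le E_1$.
\begin{enumerate}[label=(\roman*)]
\item We have
\begin{equation}\label{ILED}
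\sup_{t\ge0}E[u](t)+\|u\|_{LE^1(\R_+)}^2+\int_0^\infty\!\!\int_\Omega\frac{u^4}{\jx}\,dx\,dt\le C\,E[u](0).
\end{equation}
In particular, the energy in every bounded set tends to zero.
\item Suppose in addition that $1<\sigma<2$ and that the data are compactly supported. Then, as $t\to\infty$,
\[
\int_{B_{t/2}}e[u]\,dx+\int_\Omega u^4\,dx=O(t^{-\sigma}).
\]
Moreover $u^3\in L^1L^2$, and there is a finite energy solution of $\Box_{\tilde g}u_+=0$ such that $\|\pa(u-u_+)(t)\|_{L^2(\Omega)}\to0$.
\end{enumerate}
\end{theorem}

For stationary coefficients the theorem applies to data of every size. In particular, \eqref{ILED} holds for all finite energy solutions of \eqref{model} on any non-trapping or geometrically controlled asymptotically flat $\R^3$, and outside any non-trapping obstacle. To our knowledge, none of these cases was known. The hypothesis is close to necessary: letting the amplitude of the data tend to zero in \eqref{ILED} recovers the homogeneous linear estimate.

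The constants come from a compactness argument and are not effective. The proof uses that the nonlinearity is analytic and energy-subcritical, and it does not cover other powers.

Until Section~\ref{s:scat} we decrease $\sigma$ so that $\sigma\le1/2$, and we set
\[
\gamma=1-\sigma/2 .
\]

\section{Exterior Analysis}\label{s:ext}

The estimates of this section do not use Assumption~\ref{sv} or Assumption~\ref{lin}.

\subsection{The Multiplier Identity}

For a vector field $X$ and a function $\mu$,
\begin{equation}\label{ident}
(\Box_gu+\kappa u^3)(Xu+\mu u)=\pa_\alpha J^\alpha+\mathcal K,
\end{equation}
where
\begin{align*}
J^\alpha&=-g^{\alpha\beta}u_\beta(Xu+\mu u)+X^\alpha\Bigl(\frac12g(du,du)+\frac\kappa4u^4\Bigr),\\
\mathcal K&=g^{\alpha\beta}(\pa_\alpha X^\nu)u_\beta u_\nu-\frac12\pa_\nu(X^\nu g^{\alpha\beta})u_\alpha u_\beta+\mu g(du,du)+u\,g(d\mu,du)\\
&\qquad+\Bigl(\mu\kappa-\frac14\pa_\nu(X^\nu\kappa)\Bigr)u^4 .
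\end{align*}
Since $Pu\in L^\infty_{loc}L^2$, the integrated identity holds for finite energy solutions by approximation. By \eqref{AF}, replacing $(g,\kappa)$ with $(m,1)$ changes $\mathcal K$ by
\begin{equation}\label{err}
O\Bigl(\jx^{-\sigma}\bigl(|\pa X|+\jx^{-1}|X|+|\mu|+\jx|\pa\mu|\bigr)e[u]\Bigr).
\end{equation}

We mostly use multipliers $Mu=\phi\,\tr u+\ell u$, where $\phi(t,r)$ and $\ell(t,r)$ vanish for $r\le2$. For $v=ru$, the flat operator is
\[
r(\Box_mu+u^3)=v_{tt}-v_{rr}-r^{-2}\Delta_{S^2}v+r^{-2}v^3 .
\]
Multiplying by $\phi v_r+\ell v$ and integrating in $r$ and on $S^2$ shows that the flat bulk term is $\int Q\,dx$, with
\begin{equation}\label{Q}
\begin{split}
Q={}&\frac{\phi_r}2\bigl(u_t^2+(\tr u)^2\bigr)-\phi_tu_t\tr u+\Bigl(\frac\phi r-\frac{\phi_r}2\Bigr)\Bigl(|\ang u|^2+\frac12u^4\Bigr)\\
&+\ell\bigl((\tr u)^2-u_t^2+|\ang u|^2+u^4\bigr)-\ell_tuu_t-\frac12\ell_{rr}u^2 .
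\end{split}
\end{equation}
Let $\phi^\sharp=|\phi|+r|\pa\phi|+r|\ell|+r^2|\pa\ell|$. If $Pu+\kappa u^3=f$, then
\begin{equation}\label{mor}
\int_{t_1}^{t_2}\!\!\int Q\le C\sum_{j=1}^2\int(\phi^\sharp e)(t_j)+C\int_{t_1}^{t_2}\!\!\int r^{-1-\sigma}\phi^\sharp e+\int_{t_1}^{t_2}\!\!\int|f\,Mu| .
\end{equation}
The same holds for $Pu=f$, with all quartic terms omitted.

Fix a smooth non-increasing function $\theta$ with $\theta=1$ on $[0,1]$, $0<\theta<1$ on $(1,100)$, and $\theta=0$ on $[100,\infty)$. For $1\le\alpha\le3$ define $\Phi_\alpha$ by
\[
\Phi_\alpha(y)=y^\alpha\ \text{ for }y\le1,\qquad y\Phi_\alpha'=\alpha\theta\Phi_\alpha .
\]
Then $\Phi_\alpha\approx\min(y,1)^\alpha$. A \emph{scale} is a Lipschitz function $\rho(t)\ge1$ with $|\dot\rho|\le1/200$. If $k(r)\ge0$ is non-decreasing and $\phi=k\,\Phi_\alpha(r/\rho)$, then
\begin{equation}\label{phit}
|\phi_t|\le\phi_r/2\ \text{ everywhere},\qquad|\phi_t|\le\phi_r/200\ \text{ for }r\le\rho .
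\end{equation}
So the first two terms of $Q$ add up to at least $\frac14\phi_r(u_t^2+(\tr u)^2)$.

\subsection{Decay Away from Exceptional Times}

\begin{proposition}\label{p:ext}
There is $R_0\ge4$ with the following property. Let $u$ solve \eqref{nlw} on $[0,T]$ with $E[u]\le\cE$, and let $\rho$ be a scale. Then
\[
\int_0^T\!\!\int_{3\le r\le\rho}\frac{r^\gamma}{\rho^{1+\gamma}}\,e+\int_0^T\!\!\int_{r\ge\max(3,\rho)}\frac{u^4}r\lesssim\cE+\int_0^T\rho^{-1-\gamma}\int_{B_{R_0}}e .
\]
\end{proposition}

\begin{proof}
Take $\ell=0$ and $\phi=\chi_0\,(2-r^{-\sigma/4})\,\Phi_{1+\gamma}(r/\rho)$. Put
\[
W=r^{-1}\min(r/\rho,1)^{1+\gamma}\bigl(\mathbf 1_{r\le\rho}+r^{-\sigma/4}\bigr).
\]
For $r\ge3$ we have $\phi_r\gtrsim W$ and $r\phi_r\le(2-\sigma/4)\phi$, so $Q\gtrsim We_0'+\phi u^4/r$. For $r\le3$ we have $|Q|\lesssim\rho^{-1-\gamma}e$.

To control $u^2/r^2$, note that $W(r')\lesssim W(r)(r'/r)^\gamma$ for $r'\ge r$. Since $\gamma<1$, the function $Z(r)=\int_r^\infty W(r')r'^{-2}dr'$ is $O(W/r)$. With $v=ru$, integration by parts gives
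\[
\int_3^\infty Wr^{-2}v^2\,dr\le Z(3)v(3)^2+2\int_3^\infty Z|vv_r|\,dr .
\]
By Cauchy--Schwarz and the trace inequality,
\[
\int_{r\ge3}We_0\lesssim\int_{r\ge3}We_0'+\rho^{-1-\gamma}\int_{B_3}e .
\]
Finally $r^{-1-\sigma}\phi^\sharp\lesssim r^{-3\sigma/4}W$. The error term in \eqref{mor} is therefore absorbed for $r\ge R_0$, if $R_0$ is large. For $r\le R_0$ it is $O(\rho^{-1-\gamma}e)$.
\end{proof}

Let $\cB=\int_0^T\int_{B_{R_0}}e$. The constant scales $\rho=2R$ and $\rho=1$ give
\begin{equation}\label{extLE}
\frac1R\int_0^T\!\!\int_{A_R}e\lesssim\cE+R^{-1-\gamma}\cB,\qquad\int_0^T\!\!\int\frac{u^4}{\jx}\lesssim\cE+\cB .
\end{equation}
A variable scale gives a bound that does not involve $\cB$.

\begin{corollary}\label{c:exc}
There is a constant $C_1$ with the following property. Call $t\in[0,T]$ \emph{$R$-exceptional} if
\[
\int_{A_R}e[u](t)>C_1\cE R^{-\gamma}.
\]
Then the $R$-exceptional times are covered by $O(R^\gamma)$ intervals of length $4R$, uniformly in $u$ and $T$.
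\end{corollary}

\begin{proof}
If $C_1$ is large, there are no exceptional times for bounded $R$. So assume that $R$ is large, and that $T\ge R$. Let $t_1,\dots,t_N$ be exceptional times at mutual distances at least $2R$. Apply Proposition~\ref{p:ext} with
\[
\rho(t)=4R+\frac1{200}\min_j|t-t_j| .
\]
By \eqref{local}, an interval of length $cR$ containing $t_j$ contributes at least a constant multiple of $C_1\cE R^{-\gamma}$ to the left side. Since $\int\rho^{-1-\gamma}dt\lesssim NR^{-\gamma}$, we obtain
\[
NC_1R^{-\gamma}\lesssim1+NR^{-\gamma}.
\]
For large $C_1$ this gives $N\lesssim R^\gamma$.
\end{proof}

\section{Non-Radiating Solutions}\label{s:rigid}

In this section the coefficients are stationary. We call a solution of \eqref{nlw} on $\R\times\Omega$ \emph{non-radiating} if
\begin{equation}\label{nonrad}
\sup_{t\in\R}\int_{A_R}e[u](t)\lesssim R^{-\gamma}\qquad\text{for all }R\ge1 .
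\end{equation}
Implicit constants may now depend on the constant in \eqref{nonrad}.

\begin{theorem}\label{t:rigid}
Suppose that every solution of $Pv=0$ satisfies $\|v\|_{LE^1(\R_+)}\le K\|\pa v(0)\|_{L^2}$. Then every non-radiating solution of \eqref{nlw} is zero.
\end{theorem}

The proof has five steps.
\begin{description}
\item[Section~\ref{s:comp}] The orbit of $u$ is precompact, so its $\alpha$-limit set carries an invariant measure.
\item[Section~\ref{s:crit}] The potential $u^2$ is small compared with $r^{-2}$, uniformly in time.
\item[Section~\ref{s:osc}] The time-dependent part of this potential is smaller by a power of $r$.
\item[Section~\ref{s:carl}] Almost every solution in the limit set is independent of time near infinity.
\item[Section~\ref{s:anal}] Such a solution is analytic in time, and therefore vanishes.
\end{description}

\subsection{Compactness}\label{s:comp}

Let $v$ have finite energy, and let $R,L\ge1$. For $s\in[-L,0]$, the energy inequality gives
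\[
\|\pa v(0)\|_{L^2}\lesssim\|\pa v(s)\|_{L^2}+\|Pv\|_{L^1L^2[-L,0]}.
\]
Average in $s$, and estimate the part in $B_R$ by linear ILED and Duhamel's formula. This gives
\begin{equation}\label{obs}
\|\pa v(0)\|_{L^2}\le C\sup_{[-L,0]}\|\pa v\|_{L^2(r\ge R)}+C_R\bigl(L^{-1/2}\|\pa v(-L)\|_{L^2}+\|Pv\|_{L^1L^2[-L,0]}\bigr).
\end{equation}
In particular, suppose that $v$ is supported in $\R\times\{r\le R\}$ and has bounded energy. Taking $L$ large, we get
\begin{equation}\label{obs2}
\sup_t\|\pa v(t)\|_{L^2}\le C_R\sup_t\|Pv\|_{L^1L^2[t,t+1]} .
\end{equation}

\begin{lemma}\label{l:comp}
The orbit of a non-radiating solution is precompact in $(\dot H^1\cap L^4)\times L^2$.
\end{lemma}

\begin{proof}
Let $u_n=u(\cdot+t_n)$ converge in $L^\infty_{loc}L^2_{loc}$ to a solution $u_\infty$, which also satisfies \eqref{nonrad}. By \eqref{stri} and \eqref{nonrad}, $u_n^3\to u_\infty^3$ in $L^1L^2([-L,0]\times\Omega)$ for every $L$. Applying \eqref{obs} to $u_n-u_\infty$ gives
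\[
\limsup_n\|\pa(u_n-u_\infty)(0)\|_{L^2}\lesssim R^{-\gamma/2}+C_RL^{-1/2}.
\]
Let $L\to\infty$ and then $R\to\infty$. Convergence in $L^4$ follows from local convergence and \eqref{nonrad}.
\end{proof}

\subsection{Decay at the Critical Rate}\label{s:crit}

In this subsection and the next, $R$ is large, $t_0\in\R$ is arbitrary, and
\[
\rho(t)=\frac R4+\frac{|t-t_0|}{200},\qquad\mathcal Q=\{|t-t_0|\le cR\}\times\tilde A_R .
\]
On $\mathcal Q$ we have $3/2\le r/\rho\le16$, so $\theta(r/\rho)$ is bounded away from $0$ and $1$. We use \eqref{mor} with $t_1\to-\infty$ and $t_2\to\infty$. Our weights $\phi^\sharp$ are bounded for fixed $R$ and tend to zero pointwise as $|t|\to\infty$. By \eqref{nonrad}, the boundary terms vanish in the limit.

\begin{lemma}\label{l:crit}
A non-radiating solution satisfies
\begin{equation}\label{crit}
\sup_t\int_{A_R}e[u](t)\lesssim R^{-1}(\log2R)^{-1/2}.
\end{equation}
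Moreover, for each $R_*$ there is a time $t_*$ such that
\begin{equation}\label{sum}
\sum_{R\le R_*}R^2\|u(t_*)\|_{L^6(A_R)}^4\lesssim1,
\end{equation}
with a constant independent of $R_*$.
\end{lemma}

\begin{proof}
We will use the consequence of H\"older's inequality
\begin{equation}\label{hold}
R\int_{A_R}e\lesssim R\int_{A_R}e'+\Bigl(R\int_{A_R}e'\Bigr)^{1/2}.
\end{equation}

First take $\ell=0$ and $\phi=\chi_0\Phi_2(r/\rho)$. For $r\ge3$ we have $\phi/r-\phi_r/2=(1-\theta)\phi/r$. Hence $Q\ge0$ there, and $Q\gtrsim e'/R$ on $\mathcal Q$. The region $r\le3$ contributes $O(\rho^{-2})$ at each time. So does the error term in \eqref{mor}, because $\gamma+\sigma>1$ and therefore
\[
\sum_{R'}\min(R'/\rho,1)^2R'^{-1-\sigma-\gamma}\lesssim\rho^{-2}.
\]
As $\int\rho^{-2}dt\approx1/R$, we get $\iint_{\mathcal Q}e'\lesssim1$. By \eqref{hold} and \eqref{local},
\begin{equation}\label{crit0}
\sup_t\int_{A_R}e\lesssim R^{-1}.
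\end{equation}

Next let $\beta(r)=\chi(r/\sqrt R)$ and $k(r)=1+\int_1^r\beta(r')\,dr'/r'$. Take
\[
\phi=\chi_0\,k\,\Phi_2(r/\rho),\qquad\ell=\chi_0\,\rho^{-2}r\beta .
\]
For $3\le r\le\rho$ we have
\[
\frac{\phi_r}2=\rho^{-2}r\Bigl(k+\frac\beta2\Bigr),\qquad\frac\phi r-\frac{\phi_r}2=-\frac\ell2 .
\]
Apart from its last two terms, $Q$ is therefore at least a constant multiple of $\rho^{-2}r\beta e'$ in this region. For $r\ge\rho$ we have $\ell=0$, and $k$ is a constant comparable to $\log R$. So $Q\ge0$ there, and $Q\gtrsim R^{-1}(\log R)\,e'$ on $\mathcal Q$.

For $r\ge3$, the function $\ell_{rr}$ is supported where $r\approx\sqrt R$, and it is $O(\rho^{-2}r^{-1})$. Also $|\ell_t|\lesssim\rho^{-3}r\beta$. By \eqref{crit0}, the last two terms of $Q$ contribute $O(\rho^{-2})$ at each time. The other errors are still $O(\rho^{-2})$, since $k\lesssim\log r$. We conclude that
\[
\log R\iint_{\mathcal Q}e'+\int R\rho^{-2}\int_{3\le r\le\sqrt R}r\,e'\,dx\,dt\lesssim1 .
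\]
The first term gives \eqref{crit}, by \eqref{hold} and \eqref{local}. The second gives a time at which $\int_{3\le r\le\sqrt R}re'\lesssim1$. For $R'\ge4$, Sobolev embedding, \eqref{hold} and \eqref{crit0} give
\[
R'^2\|u\|_{L^6(A_{R'})}^4\lesssim R'\int_{A_{R'}}e' .
\]
This proves \eqref{sum}.
\end{proof}

\subsection{Decay of the Oscillating Part}\label{s:osc}

The rate in \eqref{crit} cannot be improved by a power using the exterior equation alone, because the flat equation has static solutions near infinity of size $r^{-1}(\log r)^{-1/2}$. Differences in time decay faster. For $h\in\R$, the function $d=u(\cdot+h)-u$ satisfies
\begin{equation}\label{diff}
Pd=-Vd,\qquad V=\kappa\bigl(u(\cdot+h)^2+u(\cdot+h)u+u^2\bigr).
\end{equation}

\begin{lemma}\label{l:osc}
There is $\delta\in(0,1/20]$ such that
\[
\sup_{t,h}\int_{A_R}e_0[d](t)\lesssim R^{-1-\delta}.
\]
\end{lemma}

\begin{proof}
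Fix $h$ and a dyadic $N\ge\max(h^2,4)$. Let $\omega(R)=R\min(R,N)^\delta$, and define
\[
\|d\|^2=\sup_{t,R}\omega(R)\int_{A_R}e_0[d],\qquad|d|^2=\sup_{t,\,R\ge4}\omega(R)\int_{A_R}e_0'[d].
\]
Both are finite by \eqref{crit0}. It suffices to bound $\|d\|$ independently of $h$ and $N$. In this proof, constants are independent of $\delta$ unless indicated.

\emph{Step 1: $\|d\|\le C_\delta|d|+C$.} Fix $t$. Let $m_R$ be the root mean square of $rd$ on $A_R$, so that $\int_{A_R}r^{-2}d^2\approx m_R^2/R$ for $R\ge4$. By \eqref{crit0},
\[
\|d\|_{L^2(A_R)}\le|h|\sup_t\|u_t\|_{L^2(A_R)}\lesssim|h|R^{-1/2}.
\]
Hence $m_R\lesssim|h|/R\le N^{-\delta/2}$ for $R\ge N$. For $4\le R<N$, integrating $\pa_r(rd)=r\tr d$ gives
\[
m_R\le m_{2R}+CR^{-\delta/2}|d| .
\]
Summing from $N$ downwards proves the claim.

\emph{Step 2: the multiplier.} Let $d_\perp$ be $d$ minus its spherical mean. By Poincar\'e's inequality, $\int r^{-2}d_\perp^2\le\frac12\int|\ang d|^2$ on each sphere. We multiply \eqref{diff} by $\phi\,\tr d+\ell d_\perp$, where
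\[
\phi=\chi_0\Phi_{2+2\delta}(r/\rho),\qquad\ell=4\delta\phi/r .
\]
The flat operator commutes with the spherical mean. So the flat bulk term is \eqref{Q} without quartic terms, with $d$ in the terms containing $\phi$ and $d_\perp$ in those containing $\ell$. The errors are as in \eqref{mor}. The following bounds on $Q$ hold after integration over spheres.

For $3\le r\le\rho$, the coefficient of $|\ang d|^2$ is $3\delta\phi/r$. The coefficients of $d_t^2$ and $(\tr d)^2$ are at least $(1-3\delta)\phi/r$. Moreover
\[
|\phi_t|\le\frac{\phi}{90r},\qquad|\ell_t|\le\frac{\delta\phi}{20r^2},\qquad|\ell_{rr}|\le\frac{9\delta^2\phi}{r^3}.
\]
Hence $Q\ge0$ in this region.

For $r\ge\rho$ we have $|\ell|+r|\ell_t|+r^2|\ell_{rr}|\lesssim\delta/r$, and so
\[
Q\ge\frac{\phi_r}4\bigl(d_t^2+(\tr d)^2\bigr)+(1-\theta)\frac\phi r|\ang d|^2-\frac{C\delta}r\,e_0'[d].
\]
On $\mathcal Q$, the first two terms are at least a constant multiple of $e_0'[d]/R$.

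\emph{Step 3: the errors.} Let $R_1$ be large, and put $\eta=R_1^{-\sigma}+(\log R_1)^{-1/2}$. For $R'\ge R_1$, \eqref{crit} gives $\|V\|_{L^3(A_{R'})}\lesssim\eta/R'$. Thus the potential and the metric errors on $A_{R'}$ contribute, at each time, at most
\[
C\eta\,\frac{\min(R'/\rho,1)^{2+2\delta}}{R'\omega(R')}\,\|d\|^2 .
\]
The region $r\le2R_1$ contributes at most $C_{R_1}\rho^{-2-2\delta}$. Since $\omega(R)/R$ is non-decreasing and $\omega(R)/R^{1+\delta}$ is non-increasing,
\[
\int\sum_{R'\ge\rho/2}\frac{dt}{R'\omega(R')}\lesssim\frac1{\omega(R)},\qquad
\int\sum_{R'\le\rho}\frac{(R'/\rho)^{2+2\delta}}{R'\omega(R')}\,dt\lesssim\frac1{\delta\,\omega(R)} .
\]
Therefore
\begin{equation}\label{avg}
\frac{\omega(R)}R\iint_{\mathcal Q}e_0'[d]\le C\delta|d|^2+C_\delta\eta\|d\|^2+C_{R_1}.
\end{equation}

\emph{Step 4: conclusion.} For a radial cutoff $\zeta$, the flat energy identity can be written as
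\[
\frac d{dt}\int\frac\zeta2\,e_0'[d]+\int\zeta_r\,d_t\,\tr d=\int\zeta\,d_t\,\Box_md .
\]
Take $\zeta$ supported in $\tilde A_R$ and equal to $1$ on $A_R$. Passing from $m$ to $g$ changes the density by $O(R^{-\sigma}e_0)$ and the flux by $O(R^{-1-\sigma}e_0)$. Integrate from $t$ to $t_0$, and average over $|t-t_0|\le cR$. For $R\ge2R_1$ this gives
\[
\int_{A_R}e_0'[d](t_0)\lesssim\frac1R\iint_{\mathcal Q}e_0'[d]+\frac{\eta\|d\|^2}{\omega(R)} .
\]
Together with \eqref{avg} and Step~1, we obtain
\[
|d|^2\le(C\delta+C_\delta\eta)|d|^2+C_{\delta,R_1}.
\]
Choose $\delta$ small and then $R_1$ large.
\end{proof}

Let $V_*(x)=3\kappa u(0,x)^2$. Lemma~\ref{l:osc} gives
\begin{equation}\label{close}
\|u(t)-u(0)\|_{L^6(A_R)}\lesssim R^{-(1+\delta)/2}\qquad\text{for all }t .
\end{equation}
Hence \eqref{sum} also holds with $t_*=0$, which means that
\begin{equation}\label{Vstar}
\sum_R\bigl(R\|V_*\|_{L^3(A_R)}\bigr)^2<\infty .
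\end{equation}

\subsection{Stationarity Near Infinity}\label{s:carl}

Suppose that $u\ne0$. Let $\mathcal A$ be the set of limits of $u(\cdot+t_n)$ as $t_n\to-\infty$. By Lemma~\ref{l:comp}, it is a nonempty compact set of solutions, invariant under time translation. Since $\cH$ is non-increasing, every $U\in\mathcal A$ has the same positive energy. By the Krylov--Bogolyubov theorem, $\mathcal A$ carries an invariant probability measure. We write $\EE$ for integration against it. Expectations are independent of $t$, so time derivatives have expectation zero.

Fix $h$. For $U\in\mathcal A$, define $d$ and $V$ by \eqref{diff} with $U$ in place of $u$. The bounds \eqref{crit0} and \eqref{close} pass to the limit, and they give
\begin{equation}\label{Vbd}
\int_{A_R}e_0[d]\lesssim R^{-1},\qquad\|V-V_*\|_{L^3(A_R)}\lesssim R^{-1-\delta/2},
\end{equation}
uniformly in $U$, $t$ and $h$.

We now construct the Carleman weight, as a function of $s=\log r$. Let $\delta_1=\min(\delta,\sigma)/2$. By \eqref{Vstar}, there is a positive summable sequence $b_j$ with $(2^j\|V_*\|_{L^3(A_{2^j})})^2=o(b_j)$. Put
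\[
\bc(s)=\sum_{j\ge0}b_je^{-\delta_1\langle s-j\log2\rangle}.
\]
Then $\bc$ is integrable and tends to zero. Also $|\bc'|\le\delta_1\bc$, $|\bc''|\le2\delta_1\bc$ and $\bc\gtrsim r^{-\delta_1}$. For $s\ge\log R_1$ define
\[
\varphi_1(s)=s-\int_{\log R_1}^s\int_{s'}^\infty\bc(s'')\,ds''\,ds' .
\]
If $R_1$ is large, then $\varphi_1\le s$, $\frac12\le\varphi_1'\le1$ and $\varphi_1''=\bc$. Let $w=\chi_{>R_1}d$, and set
\[
I(\tau)=\EE\int\bc\,e^{2\tau\varphi_1}\bigl(|\pa w|^2+\tau^2r^{-2}w^2\bigr)dx .
\]

\begin{lemma}\label{l:carl}
If $R_1$ is large enough, then for all $\tau\ge1/4$,
\[
I(\tau)\le C\,\EE\int r^2e^{2\tau\varphi_1}\bigl|(P+V_*)w\bigr|^2dx .
\]
The constant $C$ is independent of $\tau$, $h$ and $R_1$.
\end{lemma}

We do not assume here that $I(\tau)$ is finite.

\begin{proof}
\emph{Reductions.} For small $\lambda>0$, apply to $w$ the Fourier multiplier in time with symbol $\chi(\lambda|\xi_0|)-\chi(|\xi_0|/\lambda)$, and call the result $w^\lambda$. This operation commutes with $P+V_*$. By the spectral theorem for time translations on $L^2(\mathcal A)$, it does not increase mean squares, and
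\begin{equation}\label{gap}
\EE|\pa_tw^\lambda|^2\ge\lambda^2\,\EE|w^\lambda|^2 .
\end{equation}
Since $w$ is a difference of time translates, it has no invariant component. Hence $w^\lambda\to w$ and $\pa w^\lambda\to\pa w$ in mean square on compact sets, as $\lambda\to0$. By Fatou's lemma we may replace $w$ with $w^\lambda$, which is smooth in $t$ and lies in $H^2_{loc}$ by elliptic regularity.

Next we bend the weight. Let $\psi$ be smooth, with $\psi=0$ on $(-\infty,0]$, $0\le\psi'\le1$, and $\psi'=1$ on $[1,\infty)$. Put
\[
\varphi(s)=\tau\varphi_1(s)-(\tau-\tfrac14)\psi(s-s_0),
\]
where $s_0$ is large depending on $\tau$ and $\lambda$. Then $\frac18\le\varphi'\le\tau$, and $|\varphi''|+|\varphi'''|\lesssim\tau$. Also $\varphi\le\tau\varphi_1$, with equality for $s\le s_0$. So it suffices to prove the estimate with the weight $\varphi$ and a constant independent of $s_0$ and $\lambda$.

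At infinity we have $e^{2\varphi}=O(r^{1/2})$. By \eqref{Vbd}, the commutator with $\chi_{<R}$ then contributes $O(R^{-1/2})$ to the right side. We may therefore assume that $w$ has compact support in $x$. This preserves \eqref{gap}.

\emph{The computation.} Let $z=e^\varphi w$ and $Yz=x_jg^{j\alpha}\pa_\alpha z+\frac12z$. On the support of $w$ we have $a=0$, and
\[
e^\varphi Pw=\Box_gz+r^{-2}\bigl(2\varphi'Yz+(\varphi''-\varphi'^2+q)z\bigr),\qquad|q|+r|\nabla q|\lesssim\tau^2r^{-\sigma}.
\]
Multiply by $Yz+\nu\bc z$, where $\nu>0$ is a small constant. Then integrate in $x$ and take the expectation.

If $g=m$ and $y=r^{1/2}z$, this amounts to multiplying
\[
r^2y_{tt}-y_{ss}-\Delta_{S^2}y+2\varphi'y_s+\bigl(\tfrac14-\varphi'^2+\varphi''\bigr)y
\]
by $y_s+\nu\bc y$, and integrating in $s$ and on $S^2$. Integration by parts gives
\begin{equation}\label{carlid}
\EE\int(1-\nu\bc)z_t^2+\nu\bc|\ang z|^2+(2\varphi'+\nu\bc)r^{-2}(Yz)^2+\Gamma r^{-2}z^2\,dx,
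\end{equation}
where
\[
\Gamma=\varphi'\varphi''-\tfrac12\varphi'''+\nu\Bigl(\bc\bigl(\tfrac14-\varphi'^2+\varphi''\bigr)-\tfrac12\bc''-(\varphi'\bc)'\Bigr).
\]
For general $g$, keep the square $2\varphi'r^{-2}(Yz)^2$ as it is. Use \eqref{ident} and \eqref{err} for the term $\Box_gz$, and integrate the products $z\,Yz$ by parts. The result is \eqref{carlid}, with an error in the integrand of size
\begin{equation}\label{carlerr}
O\bigl(r^{-\sigma}(|\pa z|^2+\tau^2r^{-2}z^2)\bigr).
\end{equation}

\emph{Positivity.} For $s\le s_0$ we have $\varphi'\varphi''\ge\frac12\tau^2\bc$ and $|\varphi'''|\le\tau\delta_1\bc$. Hence $\Gamma\ge\frac14\tau^2\bc$ if $\nu$ is small. For $s\ge s_0$ we only have $|\Gamma|\lesssim\tau^2$. There, however, \eqref{gap} shows that $\EE z_t^2$ dominates any fixed multiple of $\tau^2r^{-2}\EE z^2$, once $s_0$ is large. Also
\[
z_r=r^{-1}(Yz-z/2)+O(r^{-\sigma}|\pa z|).
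\]
So \eqref{carlid} is bounded below by a constant multiple of
\[
\EE\int r^{-2}(Yz)^2+\bc\,(|\pa z|^2+\tau^2r^{-2}z^2)\,dx .
\]
Since $r^{-\sigma}=o(\bc)$, this absorbs \eqref{carlerr} when $R_1$ is large. By Cauchy--Schwarz,
\[
\EE\int\bc\,(|\pa z|^2+\tau^2r^{-2}z^2)\lesssim\EE\int r^2e^{2\varphi}|(P+V_*)w|^2+\EE\int r^2V_*^2z^2 .
\]
Finally,
\[
\int_{A_R}r^2V_*^2z^2\lesssim\bigl(R\|V_*\|_{L^3(A_R)}\bigr)^2\int_{A_R}e_0[z].
\]
By the choice of $\bc$, the last term is absorbed for large $R_1$. Since $e^\varphi\pa w=\pa z-z\pa\varphi$ and $|\pa\varphi|\le\tau/r$, the lemma follows.
\end{proof}

\begin{proposition}\label{p:stat}
There is $R_2$ such that, for almost every $U\in\mathcal A$, we have $\pa_tU=0$ in $\R\times\{r\ge R_2\}$.
\end{proposition}

\begin{proof}
We have
\[
(P+V_*)w=-(V-V_*)w+[P,\chi_{>R_1}]d .
\]
Apply Sobolev embedding to $e^{\tau\varphi_1}w$ on each $A_R$. Using \eqref{Vbd} and $r^{-\delta}\lesssim r^{-\delta/2}\bc$, we obtain from Lemma~\ref{l:carl}
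\begin{equation}\label{boot}
I(\tau)\le C\,\EE\int r^{-\delta/2}\bc\,e^{2\tau\varphi_1}\bigl(|\pa w|^2+\tau^2r^{-2}w^2\bigr)+C_{R_1}e^{2\tau\varphi_1(\log2R_1)}.
\end{equation}
Because $\varphi_1\le s$, the right side is finite whenever $I(\tau-\delta/4)$ is finite. By \eqref{Vbd}, $I(1/4)<\infty$. So $I(\tau)<\infty$ for every $\tau$.

If $R_1$ is large, we can now absorb the integral in \eqref{boot}. Letting $\tau\to\infty$ shows that, almost surely, $w=0$ for $r>2R_1$. The radius $R_1$ does not depend on $h$. Apply this to all rational $h$, and take $R_2=2R_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:rigid}}\label{s:anal}

Take $U\in\mathcal A$ as in Proposition~\ref{p:stat}. We will show that $U=0$, which contradicts the positivity of its energy.

\emph{Regularity.} The differences $d$ are supported in $\{r\le R_2\}$. By \eqref{stri}, $V$ is bounded in $L^2L^6$ on unit time intervals. So \eqref{obs2} gives
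\[
\|\pa d\|_{L^\infty L^2}\lesssim\|d\|_{L^\infty L^3}\lesssim\|d\|_{L^\infty L^2}^{1/2}\|\pa d\|_{L^\infty L^2}^{1/2}.
\]
Thus $\|\pa d\|_{L^\infty L^2}\lesssim\|d\|_{L^\infty L^2}\lesssim|h|$, and $\pa\pa_tU\in L^\infty L^2$. By elliptic regularity, $U$ belongs to the space $\cX$ with norm
\[
\|v\|_\cX=\|v\|_{L^\infty H^2}+\|\pa_tv\|_{L^\infty H^1}+\|\pa_t^2v\|_{L^\infty L^2},
\]
all norms being taken over $\R\times B_{R_2+1}$. This space is an algebra.

\emph{Analyticity.} Suppose that $v$ and $Pv$ lie in $\cX$, and that $\pa_tv$ is supported in $\{r\le R_2\}$. We claim that
\begin{equation}\label{gain}
\|\pa_tv\|_\cX\lesssim\|Pv\|_\cX .
\end{equation}
By mollification we may assume that $v$ is smooth in $t$. Applying \eqref{obs2} to $\pa_tv$ and $\pa_t^2v$ bounds $\pa\pa_tv$ and $\pa\pa_t^2v$ in $L^\infty L^2$. The equation for $\pa_tv$ and elliptic regularity then bound $\pa_tv$ in $L^\infty H^2$. This proves \eqref{gain}.

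Let $N_k=\|\pa_t^kU\|_\cX$. Applying \eqref{gain} to $\pa_t^kU$ shows inductively that $N_k$ is finite and that
\[
N_{k+1}\le C\sum_{i+j+l=k}\frac{k!}{i!\,j!\,l!}N_iN_jN_l .
\]
Hence $N_k\le y^{(k)}(0)$, where $y'=Cy^3$ and $y(0)=N_0$. So $N_k\le C^{k+1}k!$. It follows that $U$ extends holomorphically to a strip $|\operatorname{Im}t|<s_1$, with values in $H^2(B_{R_2+1})$. The extension still solves the equation.

\emph{Unique continuation.} For $|s|<s_1$ let $W(s,x)=(\pa_tU)(is,x)$. This function vanishes for $r\ge R_2$. It solves a second order equation in $(s,x)$ with locally bounded lower order coefficients and with principal symbol
\[
p=-g^{00}\xi_0^2+g^{ij}\xi_i\xi_j-2ig^{0j}\xi_0\xi_j .
\]
By \eqref{ell}, $\operatorname{Re}p$ is positive definite. Let $\xi$ and $n$ be linearly independent real covectors. Deforming $p$ to $\operatorname{Re}p$ shows that the polynomial $\zeta\mapsto p(\xi+\zeta n)$ has one root in each open half plane. In particular, the roots are simple.

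Calder\'on's theorem \cite{Cal}, \cite[Section~28.1]{Hor} states that an elliptic operator with smooth principal part, simple roots and bounded lower order terms has unique continuation across every smooth hypersurface. As $\Omega$ is connected, $W=0$. By analyticity, $\pa_tU=0$ everywhere. Testing the equation with $U$ now gives
\[
\int g^{ij}U_iU_j+\kappa U^4\,dx=0,
\]
so $U=0$.\qed

\section{Local Energy Decay}

\subsection{Proof of Theorem~\ref{main}(i)}

We first show that the solution is locally small on all but a bounded number of time intervals.

\begin{lemma}\label{l:bad}
Given $K,\cE,R$ and $\eta>0$, there are $\epsilon>0$ and $N$ with the following property. Suppose that Assumptions~\ref{sv} and~\ref{lin} hold, and that $u$ solves \eqref{nlw} with $E[u]\le\cE$ on $[0,T]$. Then
\begin{equation}\label{bad}
\|u\|_{L^\infty L^2([k,k+1]\times B_R)}>\eta
\end{equation}
holds for at most $N$ integers $k$ with $[k,k+1]\subset[0,T]$.
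\end{lemma}

\begin{proof}
Otherwise there are coefficients with $\epsilon_n\to0$, and solutions $u_n$ on $[0,T_n]$, for which the number of intervals satisfying \eqref{bad} tends to infinity.

Let $Z_{n,j}$ be the set of times within distance $j$ of $0$, of $T_n$, or of an $R'$-exceptional time of $u_n$ with $R'\le2^j$. By Corollary~\ref{c:exc}, the number of intervals $[k,k+1]$ that meet $Z_{n,j}$ is bounded in terms of $j$ alone. So we can find $j_n\to\infty$ and intervals satisfying \eqref{bad} that are disjoint from $Z_{n,j_n}$. Translate these intervals to $[0,1]$.

Along a subsequence, the coefficients converge in $C^\infty_{loc}$ to stationary ones. Linear solutions with fixed data converge weakly, so the limit operator satisfies the hypothesis of Theorem~\ref{t:rigid}. The solutions $u_n$ converge in $L^\infty_{loc}L^2_{loc}$ to a solution $u$ on $\R\times\Omega$. It is nonzero by \eqref{bad}. By weak lower semicontinuity,
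\[
\int_{A_{R'}}e[u](t)\le C_1\cE R'^{-\gamma}\qquad\text{for all }t\text{ and }R' .
\]
Thus $u$ is non-radiating, contradicting Theorem~\ref{t:rigid}.
\end{proof}

We now prove \eqref{ILED} by a bootstrap. Suppose that $\cH(t)\le3\cH(0)$ on $[0,T]$, and put
\[
\cE=\sup_{[0,T]}E[u]\lesssim E[u](0),\qquad\cB=\int_0^T\!\!\int_{B_{R_0}}e .
\]
In the rest of this subsection, constants may depend on $K$ and $E_1$. We claim that
\begin{equation}\label{claim}
\cB\lesssim\cE .
\end{equation}

Let $R\ge R_0$ be large, and apply Assumption~\ref{lin} to $\chi_{<R}u$. We have
\[
P(\chi_{<R}u)=[P,\chi_{<R}]u-\kappa\chi_{<R}u^3 .
\]
By \eqref{extLE},
\[
\|[P,\chi_{<R}]u\|_{LE^*}^2\lesssim\frac1R\int_0^T\!\!\int_{R\le r\le2R}e\lesssim\cE+R^{-1-\gamma}\cB .
\]
Since $\int_{B_{R_0}}u^4\lesssim E_1\int_{B_{R_0}}e_0$, it follows that
\[
\cB\le C\cE+CR^{-1-\gamma}\cB+C_R\int_0^T\!\!\int_{B_{2R}}u^6 .
\]
Fix $R$ so that the second term on the right is at most $\cB/4$.

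Apply Lemma~\ref{l:bad} with radius $2R$ and with the upper bound for $\cE$ given by $E_1$. On an interval $I=[k,k+1]$ where \eqref{bad} fails, \eqref{stri} and \eqref{local} give
\[
\int_I\int_{B_{2R}}u^6\le\|u\|_{L^4L^6(I\times B_{2R})}^4\|u\|_{L^\infty L^6(I\times B_{2R})}^2\le C_R\,\eta^{4/5}\int_I\int_{B_{3R}}e .
\]
By \eqref{extLE}, these intervals together contribute at most $C_R\eta^{4/5}(\cE+\cB)$. There are at most $N+1$ other intervals, counting the last incomplete one, and each contributes $O(\cE)$. Choosing $\eta$ small proves \eqref{claim}, provided $\epsilon$ is small enough for Lemma~\ref{l:bad}.

By \eqref{extLE} and \eqref{claim}, the spacetime terms in \eqref{ILED} over $[0,T]$ are $O(E[u](0))$. Then \eqref{energy} gives
\[
\cH(t)\le(1+C\epsilon)\cH(0)\le2\cH(0)\qquad\text{on }[0,T],
\]
after decreasing $\epsilon$. This closes the bootstrap and proves \eqref{ILED}. The decay of the local energy follows from \eqref{ILED} and \eqref{local}.\qed

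\subsection{Scattering}\label{s:scat}

We finally prove Theorem~\ref{main}(ii), so now $1<\sigma<2$. For large $t$, the solution is supported in $\{r\le C_2t\}$. Let
\[
G(t)=\int_{B_{t/2}}e+\int\bigl(|\ang u|^2+u^4\bigr).
\]
We use the conformal multiplier, modified near the obstacle:
\[
X=t^2\pa_t+\chi_0(r^2\pa_t+2tr\pa_r),\qquad\mu=2t\chi_0,\qquad\cC(t)=\int(J^0-\chi_0u^2)\,dx .
\]
When $(g,\kappa)=(m,1)$ and $\chi_0=1$, the bulk term in \eqref{ident} is $-\pa_t(u^2)$. The damping has a favorable sign, and there is no boundary term on $\pa\Omega$. Estimating $t^2\pa_t(g,\kappa)$ by Assumption~\ref{sv} and the other errors by \eqref{AF}, we get
\begin{equation}\label{conf}
\cC'(t)\le C\int\bigl(\epsilon t^2\jx^{-1-\sigma}+t\jx^{-\sigma}\bigr)e\,dx .
\end{equation}

\emph{Coercivity.} Extend $u$ by zero to $\mathcal O$. For radial $\zeta$,
\begin{equation}\label{ibp}
\int\zeta u_r^2=\int\zeta(\tr u)^2+\int\zeta'u^2/r .
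\end{equation}
The integrand of $\cH$ is at least $\zeta(\frac12|\pa u|^2+\frac14u^4)$, where $\zeta=\max(c_1,1-Cr^{-\sigma})$ for some $c_1\in(0,1)$. Use \eqref{ibp} with this non-decreasing function, and also with $r^2$, which cancels the term $-u^2$. We obtain
\[
\cC\ge\int(\zeta t^2+r^2)\bigl(\tfrac12e_0'+\tfrac14u^4\bigr)+2tr\,u_t\tr u\,dx-Ct\int\jx^{1-\sigma}e\,dx .
\]
For large $t$, the quantity $\zeta t^2+r^2-2tr$ is at least a constant multiple of $t^2$ when $r\le t/2$. It is at least $-Ct^{2-\sigma}$ when $r\ge t/2$. Hardy's inequality for $ru$ on $[0,t/2]$ gives $\int_{B_{t/2}}e\lesssim\int_{B_{t/2}}e'$. Hence, for large $t$ and a suitable $C'$ depending on $E_1$,
\begin{equation}\label{coer}
t^2G(t)\lesssim\cC_1(t):=\cC(t)+C't^{2-\sigma}.
\end{equation}

\emph{Growth of $\cC_1$.} Cover $[T,2T]$ by a bounded number of intervals whose length is a small multiple of $T$. Let $t_1$ be the left endpoint of one of them. By finite speed of propagation, on this interval and in $B_{T/8}$, $u$ agrees with the solution whose data at $t_1$ are $\chi_{<T/4}(u,u_t)$. These data have energy $O(G(t_1))$, which is at most a fixed multiple of $E_1$. Apply part (i) at that energy level, starting from time $t_1$. Since $\sigma>1$, we get
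\[
\int_T^{2T}\!\!\int_{B_{T/8}}\jx^{-\sigma}e\le C\sup_{[T,2T]}G,
\]
where $C$ depends on $K$ and $E_1$. Outside $B_{T/8}$, we bound the right side of \eqref{conf} by $O(T^{1-\sigma})$ using the energy. With \eqref{coer}, this yields
\[
\sup_{[T,2T]}\cC_1\le\cC_1(T)+C(\epsilon+T^{-1})\sup_{[T,2T]}\cC_1+CT^{2-\sigma}.
\]
Decrease $\epsilon$ so that $1-2C\epsilon>2^{\sigma-2}$. Iterating over large dyadic $T$ gives $\cC_1=O(t^{2-\sigma})$. Therefore $G=O(t^{-\sigma})$, which is the stated decay.

\emph{Integrability of the nonlinearity.} On $B_{t/2}$ we have $\|u\|_{L^6}^3\lesssim G^{3/2}$. On the shell $r\approx t$, we use the inequality $\|f\|_{L^6}^3\lesssim\prod_j\|\pa_jf\|_{L^2}$ in local polar coordinates. With all norms taken on a slightly larger shell,
\[
\|u\|_{L^6}^3\lesssim\bigl(\|u_r\|_{L^2}+t^{-1}\|u\|_{L^2}\bigr)\bigl(\|\ang u\|_{L^2}+t^{-1}\|u\|_{L^2}\bigr)^2\lesssim G+t^{-1/2}G^{1/2}.
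\]
In the last step we used the energy bound and $t^{-2}\|u\|_{L^2}^2\lesssim t^{-1/2}\|u\|_{L^4}^2$. So $\|u^3\|_{L^2}=O(t^{-(1+\sigma)/2})$, which is integrable.

Finally, let $u_{out}=\chi_{>2\tilde R}u$. By \eqref{ILED} and the bound just proved,
\[
\Box_{\tilde g}u_{out}=[P,\chi_{>2\tilde R}]u-\kappa\chi_{>2\tilde R}u^3\in LE^*+L^1L^2,
\]
and the norm of this function on $[T,\infty)$ tends to zero as $T\to\infty$. Let $v_T$ solve $\Box_{\tilde g}v_T=0$ with the same data as $u_{out}$ at time $T$. By \eqref{MT}, $v_T$ converges to a solution $u_+$ in the energy norm, uniformly in time, and $\|\pa(u_{out}-u_+)(t)\|_{L^2}\to0$. The energy of $u-u_{out}$ tends to zero by part (i). This completes the proof.\qed

\end{document}
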